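\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rank}{rank}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\title{A sharp reverse Minkowski theorem in $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lattice $\Z^d$ is shown to maximize $\sum_x e^{-s\|x\|_p^p}$ among
stable lattices, for all $d$, all $s>0$ and all $0<p\le 1.9$.
\end{abstract}

\maketitle

Call a lattice in $\R^d$ \emph{weakly stable} if each of its nonzero
subgroups has covolume at least one in its own span, and \emph{stable}
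if it is also unimodular. McMullen \cite{McM} reduced Minkowski's
conjecture on products of linear forms to a conjecture of Woods, namely
that $\Z^d$ has the largest covering radius of any well-rounded
unimodular lattice. Regev, Shapira and Weiss \cite{RSW} refuted Woods's
conjecture using lattices with a very dense direct summand. These are
not stable, and stable lattices can replace well-rounded ones in
McMullen's reduction \cite{SW,Sol}. So it is among stable lattices that
one expects $\Z^d$ to be extremal.

The counting form of this question is due to Regev and
Stephens-Davidowitz \cite{RS24}. Having proved their reverse Minkowski
theorem, they asked whether $\Z^d$ maximizes $\sum_x e^{-s\|x\|_2^2}$
among weakly stable lattices for every $s>0$. They showed that it does
when $s\ge (d+2)/2$ or $s\le 2\pi^2/(d+2)$. Sharp inequalities are also
known for the Epstein zeta function \cite{ERS} and for some classes of
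integral lattices \cite{Kom,SDS}. Letwin, Reis and Rothvoss \cite{LRR}
recently gave a new approach to reverse Minkowski bounds, in which the
lattice is dilated by a universal constant. Here the sharp inequality is
obtained in all dimensions and at all scales, for every exponent up to
$1.9$. The exponent $2$ itself is not reached. We write
$\|x\|_p^p=\sum_i|x_i|^p$.

\begin{thm*}
Let $\Lambda\subset\R^d$ be a weakly stable lattice, let $0<p\le 1.9$ and
let $s>0$. Then
$$
\sum_{x\in\Lambda}e^{-s\|x\|_p^p}\ \le\ \sum_{x\in\Z^d}e^{-s\|x\|_p^p},
$$
with equality only if $\Lambda=\Z^d$.
\end{thm*}

\begin{proof}
The left side is an average of Gaussian sums over random diagonal images
of $\Lambda$. In Steps 1--3 we bound Gaussian sums up to a small error
per dimension. In Steps 4--6 we show that the averaging removes this
error completely. As the diagonal matrix evolves, the lattice breaks up
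along a flag. Pieces of rank one carry no error. Pieces of higher rank
fluctuate less than a single coordinate does, and by convexity this pays
for their error.

For a lattice $L$ and a positive definite matrix $Q$ put
$\Theta_L(Q)=\sum_{x\in L}e^{-\pi x^TQx}$. Scalars stand for scalar
matrices, $\Theta(L)=\Theta_L(1)$, and $|\cdot|$ is the Euclidean norm. By
Poisson summation, a translate of $L$ has at most the Gaussian mass of
$L$. This has two standard consequences (see \cite{Ban,RS24}). First,
$\Theta(L)\le\Theta(M)\Theta(L/M)$ for every primitive subgroup $M$, where
$L/M$ is the projection of $L$ to $M^\perp$. Second, the probability
measure on $L$ proportional to $e^{-x^TQx}$ has covariance matrix at most
$\frac12Q^{-1}$. We also use that the stable lattices of a given rank form
a compact set which is closed under duality \cite{Gra,RS24}.

Let $\Delta(M)=2\log\covol(M)$, with $\Delta(0)=0$. Let $\mu(L)$ be the
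nondecreasing sequence of slopes, over the unit intervals, of the lower
convex hull of the points $(\rank M,\Delta(M))$, $M\subset L$; see
\cite{Gra}. For sequences of equal length write $b\succeq v$ if, once both
are sorted increasingly, each initial sum of $b$ is at least that of $v$.
Summation by parts shows that
\begin{equation}\label{eq:maj}
b\succeq v\quad\Longrightarrow\quad\sum\psi(b_i)\le\sum\psi(v_i)
\end{equation}
for $\psi$ convex and decreasing on $[\min v,\infty)$. If $\psi$ is
strictly convex, equality forces the sorted sequences to agree. If $L$ is
weakly stable and $Q$ has eigenvalues $e^{v_i}$, then
$\mu(Q^{1/2}L)\succeq v$.

Now let $D$ be any function on the primitive subgroups of $L$ with
$D(0)=0$ and $D-\Delta$ bounded. A flag
$0=M_0\subset\dots\subset M_k=L$ of primitive subgroups has \emph{pieces}
$M_j/M_{j-1}$, of ranks $n_j$ and \emph{slopes}
$$b_j=\big(D(M_j)-D(M_{j-1})\big)/n_j.$$
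Call a piece \emph{simple} if $M/M_{j-1}$ has slope greater than $b_j$ for
all primitive $M$ with $M_{j-1}\subsetneq M\subsetneq M_j$. Every piece
can be \emph{cut} into simple pieces with nondecreasing slopes: among the
$M$ with $M_{j-1}\subsetneq M\subset M_j$ for which the slope of
$M/M_{j-1}$ is least, insert one of least rank, and repeat with $M_j/M$.
The minimum exists since $D$ is below any given bound on only finitely
many subgroups. If $D\ge\Delta$, the slopes obtained by cutting $L$,
repeated according to rank, satisfy $b\succeq\mu(L)$, because the vertices
of their polygon lie on or above the convex hull. If $D=\Delta$, a simple
piece of slope $b$ is $e^{b/2}$ times a stable lattice.

\step{Step 1. A fourth moment inequality.}
Let $X$ be a random point of a lattice, with probabilities proportional to
$e^{-X^TQX}$. Let $\alpha,\beta\in\R^n$ be linear functions of $X$, and put
$B=\E\,\alpha\beta^T$. Then
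\begin{equation}\label{eq:four}
\Cov(|\alpha|^2,|\beta|^2)-\Var(\alpha\cdot\beta)
+\tr\big(\E\alpha\alpha^T\;\E\beta\beta^T\big)\ \ge\ \tr BB^T .
\end{equation}
To see this we use the doubling argument of \cite{RS17}. Let $\tilde X$ be
an independent copy of $X$ and $X_\pm=X\pm\tilde X$. These two vectors lie
in the same class modulo twice the lattice. Given this class, they are
independent and identically distributed. For linear forms $f,g$, let
$[f,g]$ be the conditional expectation of $f(X_+)g(X_+)$ given the class.
Expanding shows that the fourth joint cumulant of linear forms in $X$ is
$$
k(f_1,f_2,f_3,f_4)=\tfrac12\Cov\big(f_1f_2(X_+),f_3f_4(X_-)\big)
=\tfrac12\Cov\big([f_1,f_2],[f_3,f_4]\big).
$$
Since $k$ is symmetric in its arguments, the left side of \eqref{eq:four}
equals
\begin{multline*}
\sum_{i,j}\big(k(\alpha_i,\beta_j,\alpha_i,\beta_j)
-k(\alpha_i,\beta_j,\alpha_j,\beta_i)\big)+2\tr BB^T-\tr B^2\\
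=\frac14\sum_{i,j}\Var\big([\alpha_i,\beta_j]-[\alpha_j,\beta_i]\big)
+2\tr BB^T-\tr B^2 .
\end{multline*}
As $\tr B^2\le\tr BB^T$, this proves \eqref{eq:four}.

\step{Step 2. An auxiliary Gaussian bound.}
For $\frac12<c\le1$ and $t\ge1$ put
$$
h_c(t)=1+\frac{e^{-c\pi(t-1)}}{4c\pi-1}.
$$
We claim that every stable lattice $L$, of any rank $n$, satisfies
\begin{equation}\label{eq:gauss}
\Theta_L(t)\le h_1(t)^n\qquad(t\ge1).
\end{equation}
It suffices to prove this with $h_c$ in place of $h_1$, for each $c<1$.
Note that $-h_c'(1)=h_c(1)/4$. Also $\log h_c(e^b)$ is decreasing and convex
for $b\ge0$, since its second derivative has the sign of $c\pi t-h_c(t)$
at $t=e^b$.

Let $\kappa$ be the supremum of $\Theta_L(t)^{1/n}/h_c(t)$ over $t\ge1$ and
stable $L$ whose rank $n$ is below some fixed bound. Suppose $\kappa>1$.
By compactness, and since $\Theta_L(t)\to1$ uniformly as $t\to\infty$, the
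supremum is attained at some pair $(L,t)$. We fix this pair until the end
of Step 3. Put
$$
h=\kappa h_c,\qquad \vartheta=h(t)=\Theta_L(t)^{1/n},\qquad
m=-\frac{d}{dt}\Theta_L(t)^{1/n}.
$$
Cutting $Q^{1/2}L$ with $D=\Delta$ and applying \eqref{eq:maj}, we get
\begin{equation}\label{eq:barrier}
\Theta_L(Q)\le\det h(Q)\qquad\text{for all matrices }Q\ge1 .
\end{equation}
In Step 3 we deduce from this that
\begin{equation}\label{eq:key}
m\ \ge\ \frac12\int_0^\infty\frac{h(t)-h(t+y)}{y^{3/2}}\,dy .
\end{equation}
The right side equals $-h'(t)/\sqrt c$, so $m>-h'(t)$. If $t>1$ this
contradicts maximality in $t$. If $t=1$ it says that $m>\vartheta/4$. In
that case the identity $\Theta_L(t)=t^{-n/2}\Theta_{L^*}(1/t)$ shows that
$(L^*,1)$ also attains the supremum, and that the values of $m$ for $L$
and $L^*$ add up to $\vartheta/2$. This is again a contradiction.

\step{Step 3. Proof of \eqref{eq:key}.}
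For a positive definite $n\times n$ matrix $S$ and $x\in\R$, put
\begin{align*}
\Xi(S,x)&=t^{-n/2}\sum_{u,v\in L^*}e^{-\pi u^TSu-\pi|v+xu|^2/t}\\
&=(\det S)^{-1/2}\sum_{u,v\in L}e^{-\pi(u+xv)^TS^{-1}(u+xv)-\pi t|v|^2}.
\end{align*}
The two expressions agree by Poisson summation. The function $\Xi$ has
period one in $x$, decreases in $S$, and satisfies
\begin{equation}\label{eq:Xi}
\vartheta^n\le\Xi(S,x)\le\Xi(S,0),\qquad
\Xi(S,0)\ge\vartheta^n(\det S)^{-1/2}.
\end{equation}
Let $F=\log\Xi$. Choose $(u,v)$ with probability proportional to its term
in the first sum, and put $a=\sqrt\pi\,u$, $z=\sqrt\pi\,(v+xu)$ and
$\Sigma=\E\,aa^T=-\nabla_SF$. For fixed $x$, consider the following system
for positive definite matrices $S,G$ on a time interval $[0,\ell]$:
\begin{equation}\label{eq:ode}
\dot S=G^{-1},\qquad\dot G=-\Sigma(S,x),\qquad G(\ell)=\vartheta .
\end{equation}
Along a solution $\Xi/\det G$ is constant. With \eqref{eq:Xi} this gives
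\begin{equation}\label{eq:apriori}
G\ge\vartheta\ge1,\qquad\det G\le\Xi(S(0),x).
\end{equation}

Take a smooth one-parameter family of solutions with $\ell$ fixed. Denote
derivatives in the parameter by a prime, and let $\xi=x'$. Put
$$
w=\frac12S'a+\frac\xi t\,z,\qquad
\Psi=\frac{\xi^2}{2t}\tr G-\E\,w^TGw-\frac14\tr G'S'.
$$
The exponent $a^TSa+|z|^2/t$ has time derivative $a^TG^{-1}a$ and
parameter derivative $2a\cdot w$. Also $\dot S'=-G^{-1}G'G^{-1}$ and
$F_x=-\frac2t\E\,a\cdot z$. Therefore
\begin{align*}
\dot\Psi={}&-\frac{\xi^2}{2t}\tr\Sigma+\E\,w^T\Sigma w+\E\,w^TG'G^{-1}a
+\Cov(w^TGw,a^TG^{-1}a)\\
&-\frac12\Cov(a^TS'a,a\cdot w)+\frac14\tr(G'G^{-1})^2,\\
\frac\xi4(F_x)'={}&-\frac{\xi^2}{2t}\tr\Sigma
+\frac\xi t\Cov(a\cdot z,a\cdot w).
\end{align*}
On subtracting, the two covariances with $a\cdot w$ combine to
$-\Var(a\cdot w)$. Apply \eqref{eq:four} with $\alpha=G^{-1/2}a$ and
$\beta=G^{1/2}w$. With $N=G^{-1/2}G'G^{-1/2}$ we obtain
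\begin{equation}\label{eq:mono}
\dot\Psi-\frac\xi4(F_x)'\ \ge\ \tr BB^T+\tr NB+\frac14\tr N^2\ \ge\ 0 .
\end{equation}

We first deduce that \eqref{eq:ode} has exactly one solution with given
$\ell$, $x$ and $S(0)$, and that it depends smoothly on these data.
Consider the map $(\ell,x,S(\ell))\mapsto(\ell,x,S(0))$, on the relatively
open set where $\ell\ge0$ and the solution extends back to time $0$. If
$\xi=0$ and $S'(0)=0$, then \eqref{eq:mono} gives
$0=\Psi(0)\le\Psi(\ell)=-\frac\vartheta4\E|S'(\ell)a|^2$, so $S'(\ell)=0$.
Hence the map is a local diffeomorphism. It is proper by
\eqref{eq:apriori}, so it is a covering of its connected target. It has
one sheet, because it is the identity when $\ell=0$.

Let $W(\ell,S(0),x)$ be the value, on this solution, of the action
\begin{equation}\label{eq:action}
\int_0^\ell\log\big(\Xi(S,x)\det\dot S\big)\,d\tau-\vartheta\tr S(\ell).
\end{equation}
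The first variation formula gives
$$
\nabla_SW=-G(0),\qquad W_\ell=F-\log\det G-n,\qquad
W_x=\int_0^\ell F_x\,d\tau .
$$
Since $\tr G\dot S-n\ge\log\det(G\dot S)$, along any piecewise smooth path
with $\dot S>0$ we have
$\frac d{d\tau}W(\ell-\tau,S(\tau),x)\le-\log(\Xi\det\dot S)$. So $W$ is
the maximum of \eqref{eq:action} over all such paths starting at $S(0)$.

Now fix $S(0)$ and take $x$ as the parameter, so that $\xi=1$. Then
$\Psi(0)\ge0$ because $\E\,zz^T\le t/2$, and \eqref{eq:mono} yields
$$
W_{xx}\le4\Psi(\ell)\le4\vartheta\Big(\frac n{2t}
-\frac1{t^2}\,\E\big(|z|^2\,\mathbf 1_{a=0}\big)\Big).
$$
By \eqref{eq:apriori}, all eigenvalues of $S(\ell)$ tend to infinity with
$\ell$, uniformly in $x$. So $\Xi(S(\ell),x)\to\vartheta^n$ and the
probability that $a=0$ tends to one. Differentiating
$\Theta_L(t)=t^{-n/2}\Theta_{L^*}(1/t)$ shows that the right side above
tends to $4nm$. As $W$ has period one in $x$, it follows that
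\begin{equation}\label{eq:upper}
\limsup_{\ell\to\infty}\big(W(\ell,S(0),0)-W(\ell,S(0),x)\big)\le2nmx
\qquad(0\le x\le1).
\end{equation}

It remains to bound the same difference from below. Take $x>0$ small,
$S(0)=x^4$ and $\delta=x^{1/(4n)}$. We let first $\ell\to\infty$ and then
$x\to0$. Let $S$ be the solution with parameter $x$, and put
$$A=\int_0^\delta\big(\Xi(S,x)\det\dot S\big)^{1/n}d\tau .$$
The integrand is the constant $\Xi(S(\ell),x)^{1/n}/\vartheta$, so
$A\ge\delta$ and $A/\delta\to1$. On $[0,\delta]$ we have $S\le2\delta$. Sum
over $v$ first in the second formula for $\Xi$, completing the square, and
then use \eqref{eq:barrier}. This gives
\begin{align*}
\Xi(S,x)&\le(\det S)^{-1/2}\,\Theta_L(t+x^2S^{-1})\,
\Theta_L\big((S+x^2/t)^{-1}\big)\\
&\le(1+o(x))\prod_is_i^{-1/2}\,h(t+x^2/s_i),
\end{align*}
where the $s_i$ are the eigenvalues of $S$. The path is real analytic, so
its eigenvalues and eigenvectors may be chosen analytic. Then
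$\det\dot S\le\prod\dot s_i$ by Hadamard's inequality, and H\"older's
inequality gives
$$
A\le(1+o(x))\prod_iI_i^{1/n},\qquad
I_i=\int_{x^4}^{s_i(\delta)}h(t+x^2/r)\,\frac{dr}{\sqrt r}.
$$
Put $J_i=2\vartheta(s_i(\delta)^{1/2}-x^2)\ge I_i$. Since $A\ge\delta$ and
all $s_i(\delta)\le1$, each $s_i(\delta)$ is at least a constant times
$\delta^{2n}=\sqrt x$. Writing $\mathcal I$ for the integral in
\eqref{eq:key}, we therefore have
$$
J_i-I_i=x\int_{x^2/s_i(\delta)}^{x^{-2}}\frac{h(t)-h(t+y)}{y^{3/2}}\,dy
=(\mathcal I+o(1))\,x .
$$
The geometric mean is superadditive, so
$\prod J_i^{1/n}\ge A+(\mathcal I+o(1))x$.

For the parameter $0$, use the path whose square root moves linearly from
$x^2$ to $S(\delta)^{1/2}$ during $[0,\delta]$, and which agrees with $S$
afterwards. By \eqref{eq:Xi}, its integrand in \eqref{eq:action} is at
least $\log\prod(J_i/\delta)$ on $[0,\delta]$. Afterwards it is at least the
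integrand of $S$ with parameter $x$. Hence
$$
W(\ell,x^4,0)-W(\ell,x^4,x)\ge n\delta\log\frac{\prod J_i^{1/n}}A
\ge(n\mathcal I+o(1))\,x .
$$
Comparison with \eqref{eq:upper} gives $2m\ge\mathcal I$. This proves
\eqref{eq:key}, and with it \eqref{eq:gauss}.

\step{Step 4. Estimates in one variable.}
Let $Z^0(b)=\Theta_\Z(e^b)$. Let $Z^1(b)=h_1(e^b)$ for $b\ge0$, and extend
$Z^1$ to $\R$ by the functional equation $Z(b)=e^{-b/2}Z(-b)$, which $Z^0$
also satisfies. The extension is $C^1$ because $-h_1'(1)=h_1(1)/4$. By
\eqref{eq:gauss} and duality,
\begin{equation}\label{eq:piece}
\Theta(e^{b/2}L)\le Z^1(b)^n\qquad
\text{for $L$ stable of rank $n$ and $b\in\R$.}
\end{equation}
Put $Y=Z^1-Z^0$, $\lambda(b)=\pi e^{|b|}$ and
$q(b)=e^{-\lambda(b)}\max(1,e^{-b/2})$. Since
$e^\pi/(4\pi-1)=2.000687\ldots$ and
$2\sum_{k\ge2}e^{-\pi(k^2-1)}<0.000162$, we have
$$
0.0005\,q\le Y\le0.0007\,q .
$$
Fix $\eps\in[0,1]$ and let $Z=Z^\eps=Z^0+\eps Y$. For $b>0$, termwise
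differentiation gives
$$
Z''+\tfrac12Z'\ge2\lambda(\lambda-\tfrac32)\,q\ge\lambda^2q .
$$
The same holds for $b<0$, since all three expressions obey the functional
equation. Thus $e^{b/2}Z'$ increases to its limit $0$, and $Z$ is
decreasing. Consequently $e^{b/2}Z(b)=Z(-b)$ is increasing, and
$\eta=-2Z'/Z$ lies in $[0,1]$. Moreover $Z$ is strictly log-convex, as
$$
(\log Z)''=\frac{Z''+\frac12Z'}Z+\frac{\eta(1-\eta)}4\ge\frac{\lambda^2q}Z .
$$
For $y\ge0$ define
\begin{align*}
R(b,y)&=Z(b+y)-Z(b)-2(1-e^{-y/2})Z'(b),\\
\gamma(b,y)&=q(b)\min\Big(\frac{\lambda(b)^2y^2}6,\frac\eps{3000}\Big)\,
\mathbf 1_{\lambda(b)y\le1/5},
\end{align*}
and for $\omega>0$ let $y_\omega=\log(1+1/\omega)$. We need five facts, in
which $K$ is an absolute constant.
\begin{enumerate}
\item[(a)] $R(b,y)-\gamma(b,y)$ is nonnegative and nondecreasing in $y$.
\item[(b)] $Z(b+y/2)^2/Z(b)\le Z(b+y)-\gamma(b,y)$.
\item[(c)] $\eps\,e^{-y/2}\,Y(b+y')\ge\gamma(b,y)$ for $0\le y'\le y$.
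\item[(d)] $\int_0^\infty\gamma(b,y_\omega)\,d\omega\ge40\sqrt\eps\;Y(b)$.
\item[(e)] $Z(b+y)-Z(b)-yZ'(b)\le Ky^2Z(b)$.
\end{enumerate}
Fact (e) holds because $Z''/Z$ is bounded and $Z$ is decreasing. For the
others write $\lambda=\lambda(b)$ and $q=q(b)$. If $\lambda y\le1/5$, then
$y<0.064$ and $e^{-y/2}>0.96$. On $[b,b+y]$ the functions $q(\cdot)$ and
$\lambda(\cdot)^2q(\cdot)$ then have logarithmic derivative at least
$-e^y\lambda$, so they stay above $0.8$ times their values at $b$. This
gives (c), as $0.96\cdot0.8\cdot0.0005>1/3000$. Next,
$$
\partial_yR=\int_0^ye^{-(y-r)/2}\,(Z''+\tfrac12Z')(b+r)\,dr
$$
is always nonnegative, and is at least $\lambda^2qy/3$ when
$\lambda y\le1/5$. This gives (a). When $\lambda y\le1/5$, the second
difference of $\log Z$ over $b,b+y/2,b+y$ is at least
$0.2\lambda^2qy^2/Z(b)$. Since $Z(b+y/2)^2\ge e^{-y/2}Z(b)^2$, we get
$$Z(b+y)-Z(b+y/2)^2/Z(b)\ge0.96\cdot0.2\,\lambda^2qy^2\ge\gamma(b,y).$$
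For larger $y$, (b) is just log-convexity. Finally, on the support of
$\gamma$ we have $|d\omega/dy|=(2\sinh\frac y2)^{-2}\ge0.99\,y^{-2}$. So the
integral in (d) is at least
\begin{align*}
0.99\,\lambda q\int_0^{1/5}\min\Big(\frac16,\frac\eps{3000\,r^2}\Big)dr
&=0.99\,\lambda q\,\Big(\frac13\sqrt{\frac\eps{500}}-\frac\eps{600}\Big)\\
&\ge0.04\sqrt\eps\,q\ \ge\ 40\sqrt\eps\;Y(b).
\end{align*}

Suppose that $Z,Y,R,\gamma$ are all averaged over the same random shift of
$b$. Then (a)--(e), log-convexity and the bound $0\le-2Z'/Z\le1$ remain
true. For (b) and log-convexity this follows from the Cauchy--Schwarz
inequality. The other properties are linear.

\step{Step 5. A random flag.}
Let $T=1/20$ and $\Omega>0$. Let $U_1(\tau),\dots,U_d(\tau)$, for
$0\le\tau\le T$, be independent compound Poisson processes started at $0$
and compensated to have mean zero. Each makes jumps of size $y_\omega$ at
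rate $d\omega$, for $0<\omega<\Omega$. For $u\in\R^d$ let $e^{u/2}$ be the
diagonal matrix with entries $e^{u_i/2}$. We show that every lattice
$L\subset\R^d$ satisfies
\begin{equation}\label{eq:trunc}
\E\,\Theta\big(e^{U(T)/2}L\big)\le e^{KdT/\Omega}
\prod_{k=1}^d\E\,Z^0\big(\mu_k(L)+U_1(T)\big).
\end{equation}

For a primitive subgroup $M\subset L$ consider the martingale
$$
D_\tau(M)=\E\big(\Delta(e^{U(T)/2}M)\,\big|\,U(\tau)\big).
$$
By the Cauchy--Binet formula, $\Delta(e^{u/2}M)$ is convex in $u$, with
partial derivatives in $[0,1]$. Hence $D_0\ge\Delta$, the difference
$D_\tau-\Delta$ is bounded, and between jumps $D_\tau(M)$ is continuous in
$\tau$, uniformly in $M$.

At time $0$, cut $L$ into simple pieces for $D_0$. Afterwards, cut a piece
as soon as it ceases to be simple for $D_\tau$. Pieces are never merged.
Being simple is an open condition and there are fewer than $d$ cuts, so
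this defines a flag at every time. Let its pieces have ranks $n_j$ and
slopes $b_j$. The slopes need not stay in increasing order.

At time $\tau$ take $\eps=(20\tau)^2$, so that $\dot\eps=40\sqrt\eps$. Let a
bar denote averaging over a shift distributed as $U_1(T-\tau)$. Put
$$
(Z_j,\gamma_j)=
\begin{cases}
(\bar Z^0,\,0)&\text{if }n_j=1,\\
(\bar Z^\eps,\,\bar\gamma)&\text{if }n_j\ge2,
\end{cases}
\qquad\quad P_\tau=\prod_jZ_j(b_j)^{n_j}.
$$
By \eqref{eq:piece} we have $P_T\ge\Theta(e^{U(T)/2}L)$. By
\eqref{eq:maj}, $P_0$ is at most the product in \eqref{eq:trunc}. So it is
enough to show that $e^{-Kd\tau/\Omega}P_\tau$ is a supermartingale. By
continuity, a cut made between jumps produces pieces of equal slope. Since
$Z^0\le Z^\eps$, such a cut cannot increase $P$. It remains to bound the
combined rate of change due to the jumps and to the motion between them.

Suppose $U_i$ jumps by $y_\omega$. Adding $y_\omega$ to $u_i$ increases
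$\Delta(e^{u/2}M)$ by $\log(1+C/\omega)$, where $C$ is the squared length of
the projection of the $i$th standard basis vector $e_i$ to the span of
$e^{u/2}M$. Let $0=C_0\le C_1\le\dots\le 1$ be these numbers for the
members of the flag, at $u=U(T)$. In the following formulas, expectations
are conditional on the state before the jump. The jump increases $n_jb_j$
by
$$
y_{ij}=\E\int_{C_{j-1}}^{C_j}\frac{dC}{\omega+C}\ \ge0 .
$$
The numbers $c_{ij}=\E(C_j-C_{j-1})$ do not depend on $\omega$, and
$\sum_ic_{ij}=n_j$. For a set $J$ of indices put $c=\sum_{j\in J}c_{ij}$.
The integrand above is decreasing in $C$ and the logarithm is concave, so
$\sum_{j\in J}y_{ij}\le\log(1+c/\omega)$. Rescaling $\omega$, we find that
for every nondecreasing $\chi$ with $\chi(0)=0$,
\begin{equation}\label{eq:push}
\int_0^\Omega\chi\Big(\sum_{j\in J}y_{ij}\Big)d\omega
\le\sum_{j\in J}c_{ij}\int_0^\infty\chi(y_\omega)\,d\omega .
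\end{equation}

Put $f_j(y)=Z_j(b_j+y)/Z_j(b_j)$. The jump, together with any cuts that it
causes, multiplies the $j$th factor of $P$ by some number $\phi_{ij}$. We
claim that, with $y=y_{ij}$,
\begin{equation}\label{eq:gain}
\phi_{ij}\le f_j(y)-\gamma_j(b_j,y)/Z_j(b_j).
\end{equation}
This is an equality if $n_j=1$, so let $n_j\ge2$. The jump does not
decrease $D_\tau(M)-D_\tau(M_{j-1})$ for any $M\supset M_{j-1}$. So the new
slopes, repeated according to rank, are $b_j+r_k$ with
$0\le r_1\le\dots\le r_{n_j}$ and $\sum r_k=y$. If the last new piece has
rank at least two, then every $r_k\le y/2$. By log-convexity
$\phi_{ij}\le\prod f_j(r_k)\le f_j(y/2)^2$, and (b) gives \eqref{eq:gain}.
If the last new piece has rank one, its function changes from
$\bar Z^\eps$ to $\bar Z^0$. With $r=r_{n_j}$, log-convexity and
$f_j(y-r)\ge e^{-y/2}$ give
$$
\phi_{ij}\le f_j(y-r)\Big(f_j(r)-\frac{\eps\bar Y(b_j+r)}{Z_j(b_j)}\Big)
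\le f_j(y)-\frac{\eps e^{-y/2}\,\bar Y(b_j+r)}{Z_j(b_j)},
$$
and (c) gives \eqref{eq:gain}.

Let $\eta_j=-2Z_j'(b_j)/Z_j(b_j)\in[0,1]$ and
$g_j(y)=1-\eta_j+\eta_je^{-y/2}$. Write the right side of \eqref{eq:gain}
as $g_j(y)+\rho_j(y)$. By (a), $\rho_j$ is nonnegative and nondecreasing,
and $\rho_j(0)=0$. All the numbers $\phi_{ij}$ and $g_j(y_{ij})$ lie in
$[0,1]$, so replacing the factors one at a time gives
$$
\prod_j\phi_{ij}\le\prod_jg_j(y_{ij})+\sum_j\rho_j(y_{ij}).
$$
Let $H(y)=e^{-y/2}-1+y/2$, which is increasing for $y\ge0$. If the random
set $J$ contains each $j$ independently with probability $\eta_j$, then
$$
\prod_jg_j(y_{ij})-1+\frac12\sum_j\eta_jy_{ij}
=\E_J\,H\Big(\sum_{j\in J}y_{ij}\Big).
$$
Since $D_\tau$ is a martingale, between jumps we have
$n_j\dot b_j=-\sum_i\int_0^\Omega y_{ij}\,d\omega$. So the jumps and the
motion of the slopes change $P$ at the mean relative rate
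\begin{equation}\label{eq:rate1}
\sum_i\int_0^\Omega\Big(\prod_j\phi_{ij}-1
+\frac12\sum_j\eta_jy_{ij}\Big)d\omega
\le\sum_jn_j\int_0^\infty(\eta_jH+\rho_j)(y_\omega)\,d\omega,
\end{equation}
where we used \eqref{eq:push} and $\sum_ic_{ij}=n_j$. The functions $Z_j$
also depend on time, and at the point $b_j$,
$$
\frac{\partial_\tau Z_j}{Z_j}
=-\int_0^\Omega\Big(f_j(y_\omega)-1+\frac{\eta_jy_\omega}2\Big)d\omega
+\mathbf 1_{n_j\ge2}\,\frac{40\sqrt\eps\;\bar Y}{Z_j}.
$$
The integrand equals $\eta_jH+\rho_j+\gamma_j/Z_j$. By (e), extending the
integral to infinity changes it by at most $K/\Omega$. Hence (d) gives
\begin{equation}\label{eq:rate2}
\frac{\partial_\tau Z_j}{Z_j}\le\frac K\Omega
-\int_0^\infty(\eta_jH+\rho_j)(y_\omega)\,d\omega .
\end{equation}
Multiply \eqref{eq:rate2} by $n_j$, sum over $j$, and add \eqref{eq:rate1}.
The total rate is at most $Kd/\Omega$. Thus $e^{-Kd\tau/\Omega}P_\tau$ is a
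nonnegative local supermartingale, hence a supermartingale, and
\eqref{eq:trunc} follows.

\step{Step 6. Conclusion.}
Increasing $\Omega$ adds independent terms of mean zero to $U(T)$, and
$\int_0^\infty y_\omega^2\,d\omega<\infty$. So as $\Omega\to\infty$, $U(T)$
converges almost surely and in $L^2$ to a vector $U$. Its coordinates are
independent and infinitely divisible, with L\'evy density
$Te^y/(e^y-1)^2$ on $y>0$. Put $\psi(b)=\log\E Z^0(b+U_1)$. This is finite,
since $Z^0(b)\le1+e^{-b/2}$ and there are no negative jumps. It is also
decreasing and strictly convex. Apply Fatou's lemma on the left of
\eqref{eq:trunc} and Jensen's inequality on the right. For every lattice
$L\subset\R^d$ we get
\begin{equation}\label{eq:exact}
\E\,\Theta(e^{U/2}L)\le\exp\sum_k\psi(\mu_k(L)).
\end{equation}

Let $\sigma$ be the positive stable random variable with
$\E e^{-r\sigma}=e^{-r^{p/2}}$ for $r\ge0$. Integrating against $r^{z-1}$
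gives $\E\sigma^{-z}=\Gamma(1+2z/p)/\Gamma(1+z)$. By the classical formula
$$
\log\Gamma(1+z)=\Gamma'(1)\,z+\int_0^\infty\frac{e^{-zy}-1+zy}{y(e^y-1)}\,dy,
$$
the variable $\log\sigma$ is infinitely divisible, with L\'evy density
$$
\frac1y\Big(\frac1{e^{py/2}-1}-\frac1{e^y-1}\Big)
>\Big(1-\frac p2\Big)\frac{e^y}{(e^y-1)^2}\qquad(y>0).
$$
The inequality holds because $1/(e^y-1)$ is strictly convex. Since
$p\le1.9$ we have $1-p/2\ge T$. So there are independent, identically
distributed, nonconstant variables $V_1,\dots,V_d$, independent of $U$,
such that each $U_i+V_i$ has the law of $\log(s^{2/p}\sigma/\pi)$. Then
$\E\exp(-\pi e^{U_i+V_i}r^2)=e^{-s|r|^p}$ for $r\in\R$. As $\Lambda$ is
weakly stable, $\mu(e^{V/2}\Lambda)\succeq V$. Now \eqref{eq:exact} and
\eqref{eq:maj} give
\begin{align*}
\sum_{x\in\Lambda}e^{-s\|x\|_p^p}=\E\,\Theta(e^{U/2}e^{V/2}\Lambda)
&\le\E\exp\sum_k\psi\big(\mu_k(e^{V/2}\Lambda)\big)\\
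&\le\E\exp\sum_i\psi(V_i)=\Big(\sum_{k\in\Z}e^{-s|k|^p}\Big)^d .
\end{align*}

If equality holds, then almost surely $\mu(e^{V/2}\Lambda)$ is the
increasing rearrangement of $V$. For each $i$, with positive probability
$V_i$ is strictly smaller than all the other $V_j$. Then $(1,V_i)$ is a
vertex of the convex hull defining $\mu$. So some nonzero $x\in\Lambda$
satisfies $\sum_je^{V_j}x_j^2=e^{V_i}$, and $|x|\ge1$ forces $x=\pm e_i$.
Thus $\Lambda\supset\Z^d$. Since $\covol(\Lambda)\ge1$, we conclude that
$\Lambda=\Z^d$.
\end{proof}

\begin{remark*}
For $p=1$ the bound is $\coth(s/2)^d$. For every $p\le1.9$ and $r>0$, the
theorem shows that a weakly stable lattice has at most
$$\Big(\inf_{s>0}\ e^{sr}\sum_{k\in\Z}e^{-s|k|^p}\Big)^d$$
points with $\|x\|_p^p\le rd$. This exponential rate is the best possible,
since $\Z^d$ attains it; see \cite{EOR}. By Solan's theorem that every
orbit of the diagonal group contains a stable lattice \cite{Sol}, any
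unimodular lattice satisfies all these bounds at once after one diagonal
change of variables of determinant one.

Step 6 allows a different $s$ in each coordinate. By Bernstein's theorem,
$\Z^d$ therefore also maximizes $\sum_x\prod_if_i(|x_i|^{1.9})$ for all
bounded completely monotone functions $f_1,\dots,f_d$ that vanish at
infinity. The question of \cite{RS24} is the case $p=2$ of the inequality in
the theorem. The method does not settle it, because a definite amount of
randomness is needed to absorb the difference $Y$. No claim is made here
about the covering radius or about Minkowski's conjecture. The use of an
extremal stable lattice together with the canonical filtration, as in
Step~2, goes back to \cite{SW,RS24}.
\end{remark*}

\end{document}
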